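# Modularity lifting beyond parallel weight one: the odd orthogonal case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue for $\mathrm{SO}_{2g+1}$, for every $g$, of the weight one modularity lifting theorem of Kassaei, Sasaki and Tian, which concerns $\mathrm{SO}_3=\mathrm{PGL}_2$. The Hodge–Tate weight $0$ may occur three times, and every other weight twice. This is the whole range of weights seen by the coherent cohomology of Hilbert–Siegel varieties. The main ingredient is a classicality criterion for Shimura varieties of Hodge type in any non-degenerate singular weight. We deduce a potential automorphy theorem.

## 1. Introduction

Buzzard and Taylor [BT] proved the first modularity lifting theorem in weight one. Kassaei, Sasaki and Tian [KST] extended it to totally real fields unramified at $p$, allowing the representation to be tamely ramified at $p$. These restrictions were removed by Pilloni–Stroh [PS] and Sasaki [Sa], who completed the proof of the Artin conjecture for totally odd two-dimensional representations.

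The adjoint of a weight one representation is orthogonal of dimension $3$, with Hodge–Tate weights $0,0,0$. The next case, with weights $1,0,0,0,-1$, is that of abelian surfaces, treated by Boxer–Calegari–Gee–Pilloni [BCGP1, BCGP2]. Here we treat all odd dimensions. As in weight one, the case of most interest is that of a threefold weight $0$. Such a weight cannot be regular for the Levi subgroup of a unitary Shimura datum, so we work with symplectic groups.

The proof in [KST] glues companion forms by comparing $q$-expansions. In higher rank the expected forms need not be holomorphic. Pan [Pa] found another method, in which the obstruction to classicality is the Sen operator on completed cohomology. It was extended to Siegel threefolds in [BCGP2], using higher Coleman theory and a multiplicity one theorem; see also [J] for Hilbert modular forms. We follow Pan's idea, with the geometric results of Rodríguez Camargo [RC].

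Our argument has three steps. We first translate to a regular infinitesimal character, where classical coherent cohomology appears as Lie algebra cohomology. (Translation functors are used in this setting in [QS] and [LP].) Next we discard the non-dominant terms of the BGG resolution. This rests on the absence of invariant holomorphic forms on a Shimura variety. Finally we detect the remaining term by the growth of Ext groups over $\mathbf C_p[N_1,\dots,N_r]/(N_i^2)$, where the $N_i$ are the nilpotent parts of the Sen operator along the $r$ walls containing the weight. This gives the following result, stated precisely as Theorem 3.2.

**Theorem 1.1.** *Consider an ordinary eigensystem of non-degenerate singular weight on a Shimura variety of Hodge type. Suppose that it occurs only in the middle degree and not on the boundary. If the operators $N_i$ have the form $\left(\begin{smallmatrix}0&b_i\\0&0\end{smallmatrix}\right)$ on separate tensor factors, with commuting nilpotent $b_i$, then the eigensystem is classical.*

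Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension $E/\mathbf Q_p$. We give the cyclotomic character $\epsilon$ the Hodge–Tate weight $1$. The group $\mathrm{SO}_n$ is split.

**Theorem 1.2.** *Let $n=2g+1\ge3$, let $p>n$ be a prime, and let $F$ be a totally real field of degree $d\ge3$. Let $\rho:G_F\to\mathrm{SO}_n(\mathcal O)$ be continuous. Assume:*

1. *$\rho$ is unramified almost everywhere, and $\operatorname{tr}\rho(c)=\pm1$ for every complex conjugation $c$.*
2. *For $v\mid p$, the restriction $\rho|_{G_{F_v}}$ is Hodge–Tate and lies in a Borel subgroup, with pairwise distinct diagonal characters $\chi_{v,1},\dots,\chi_{v,g},1,\chi_{v,g}^{-1},\dots,\chi_{v,1}^{-1}$, the first being the subrepresentation. For each $\tau:F_v\to\overline{\mathbf Q}_p$, the weights $h_{\tau,j}$ of the $\chi_{v,j}$ satisfy $h_{\tau,1}\ge\dots\ge h_{\tau,g}\ge0$.*
3. *For each $\tau$, the weight $0$ occurs in $\rho$ at most three times, and every other weight at most twice.*
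4. *There is an odd prime $\ell\neq p$, split completely in $F$ and unramified for $\rho$, such that for each $v\mid\ell$ no two of the $n$ eigenvalues of $\bar\rho(\mathrm{Frob}_v)$ have ratio $\ell$.*
5. *There is a CM quadratic extension $K/F$ with $\zeta_p\notin K$ such that $\bar\rho(G_{K(\zeta_p)})$ is adequate in the sense of [T1], and $\bar\rho|_{G_K}\otimes\bar\epsilon^{-g}$ arises from an ordinary, regular algebraic, conjugate self-dual, cuspidal representation of $\mathrm{GL}_n(\mathbf A_K)$.*

*Then there is a square-integrable automorphic representation of $\mathrm{Sp}_{2g}(\mathbf A_F)$ whose Satake parameter at almost every $v$ is $\rho(\mathrm{Frob}_v)^{ss}$. Its Hecke eigenvalues occur in the interior coherent cohomology of a Hilbert–Siegel variety. In particular, almost all the Frobenius polynomials of $\rho$ have coefficients in one number field, and $\rho$ is automorphic for $\mathrm{GL}_n$.*

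**Remark 1.3.** The infinitesimal character attached to an irreducible automorphic vector bundle is given at each $\tau$ by distinct integers $k_1,\dots,k_g$. The multisets $\{0,\pm k_j\}$ are exactly those allowed by (3). In this sense (3) is optimal, and we prove nothing for other weights.

The ramification of $F$ and of $\rho$ at $p$ may be wild. For $g=1$, however, our residual and distinctness hypotheses are stronger than those of [KST]: the gain is in the rank. If $d\le2$, the theorem applies after a suitable abelian base change in which $p$ splits.

**Theorem 1.4.** *Let $p\ge2(n+1)$, and let $\rho:G_{\mathbf Q}\to\mathrm{SO}_n(\mathcal O)$ satisfy (1)–(3), the ratio of any two diagonal characters having infinite order. Suppose that $\bar\rho(G_{\mathbf Q(\zeta_p)})$ is absolutely irreducible and contains an element with $n$ distinct eigenvalues. Then $\rho$ becomes automorphic over a totally real Galois extension of $\mathbf Q$.*

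For example, (3) allows the Hodge numbers $(2,3,2)$. It holds for every $G_2$-valued representation whose weights are not all zero.

Theorems 1.2 and 1.4 use Arthur's classification [A]. They share its dependence on the twisted weighted fundamental lemma, discussed in the introduction of [BCGP2]. Theorem 1.1 does not use [A].

### 1.5. Notation

In §§2–5, $(G,X_G)$ is a Shimura datum of Hodge type and dimension $D$, with $G_{\mathbf Q_p}$ quasi-split and Borel subgroup $B=TN$. Lie algebras are taken over $C=\mathbf C_p$. Let $W$ be the Weyl group and $\delta$ the half-sum of the positive roots. Put $y\cdot\nu=y(\nu+\delta)-\delta$.

The Verma module of highest weight $\nu$ is $M(\nu)$. Objects of the category $\mathscr O$ have algebraic weights, so they carry an algebraic action of $B$. We refer to [Hu] for standard facts on $\mathscr O$.

Let $\mu$ be the Hodge cocharacter, with the sign fixed by (A2) below. Let $L$ be its centralizer and $\mathfrak l=\operatorname{Lie}L$. Fix a neat tame level $K^p$, and let $\mathbf T$ be the spherical Hecke algebra at the good primes.

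### 1.6. The Shimura variety at infinite level

Let $\mathcal X$ be the inverse limit of the adic toroidal compactifications over $C$, over all levels and cone decompositions. It is a spectral space of cohomological dimension at most $D$, with an action of $G(\mathbf A_f)$ and a Hodge–Tate map to a flag variety $\mathcal F\ell$. Let $\mathcal A$ be the sheaf of functions which are locally analytic at $p$ and smooth away from $p$. Let $\mathcal A_c\subset\mathcal A$ be the ideal of the boundary.

A representation $\mathcal V$ of $L$ defines an equivariant bundle on $\mathcal F\ell$, and we write $\mathcal A\otimes\mathcal V$ for its pullback. We use the following results of [RC]; see also [BCGP2, §4].

**(A1)** We have $H^j(\mathcal X,\mathcal A)^{K^p}=(\widetilde H^j(K^p)\hat\otimes C)^{la}$. The same holds for $\mathcal A_c$ and $\widetilde H^j_c$.

**(A2)** The bundle $\mathfrak n^0\subset\mathcal O_{\mathcal F\ell}\otimes\mathfrak g$ of nilpotent radicals kills $\mathcal A$. So the bundle of Levi algebras acts $\mathcal O_{\mathcal F\ell}$-linearly on $\mathcal A\otimes\mathcal V$. The resulting action of the centre $Z(\mathfrak l)$ of $U(\mathfrak l)$ commutes with $\mathfrak g$ and $G(\mathbf A_f)$, and $Z(\mathfrak g)$ acts through the Harish-Chandra map to $Z(\mathfrak l)$.

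We index the characters of $Z(\mathfrak l)$ by $\mathfrak t^*/W_L$, so that restriction to $Z(\mathfrak g)$ is the projection to $\mathfrak t^*/W$. The Sen operator on the groups in (A1) is given by the central element $\theta$ of $\mathfrak l$ defined by $\mu$. Its value at a character $\xi$ is $\langle\xi,\mu\rangle+\text{const}$.

**(A3)** The Lie algebra cohomology sheaf $\mathcal H^i(\mathfrak g,\mathcal A\otimes\mathcal V)$ is $(\mathcal A\otimes\mathcal V\otimes\wedge^i\mathfrak n^{0\vee})^{\mathfrak g}$. It is the direct limit of the canonical extensions of the automorphic bundle $\Omega^i\otimes\mathcal V$, and $\theta$ acts on it by $\pm i$, with a fixed sign. For $\mathcal A_c$ one gets the subcanonical extensions.

## 2. Preliminaries on locally analytic cohomology

Fix a small compact open subgroup $B_0=T_0N_0$ of $B(\mathbf Q_p)$. Fix $t\in T(\mathbf Q_p)$ with $tN_0t^{-1}\subset N_0$ and $|\beta(t)|<1$ for all positive roots $\beta$. Let $\mathcal B$ be one of $\mathcal A$, $\mathcal A_c$, $\mathcal A/\mathcal A_c$, possibly tensored with some $\mathcal V$. For a complex $X$ of $\mathfrak g$-modules put
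$$\operatorname{Ext}^i(X,\mathcal B)=H^i(\mathcal X,R\mathrm{Hom}_{\mathfrak g}(X,\mathcal B)).$$
For $X\in D^b(\mathscr O)$, the group $B(\mathbf Q_p)\times G(\mathbf A_f^p)$ acts on this space. The action is smooth, since $\mathfrak b$ acts trivially by Cartan's homotopy formula. Let $[X,\mathcal B]^i$ denote the invariants under $B_0K^p$. This is a cohomological functor of $X$, with values in modules over $\mathbf T[U]$, where
$$U=\sum_{\gamma\in N_0/tN_0t^{-1}}\gamma t.$$

Fix an algebraic weight $\lambda$, an element $a\in C$ with $|a\lambda(t)|=1$, and an eigensystem $\mathbf T\otimes C\to C$ with kernel $\mathfrak m$. Call a $\mathbf T[U]$-module *good* if it is a sum $Y_0\oplus Y_1$, where $Y_0$ is finite-dimensional and $U-a$ is nilpotent on $Y_0$ and bijective on $Y_1$. Put $Y^\natural=(Y_0)_{\mathfrak m}$, and call $Y$ *null* if it is good and $Y^\natural=0$.

Both classes are closed under kernels, cokernels, extensions and direct summands, and $\natural$ is exact on good modules.

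**Lemma 2.1.** *Let $\mathcal B=\mathcal A$ or $\mathcal A_c$. Every $[M(\nu),\mathcal B]^i$ is good. It is null if $\nu<\lambda$.*

*Proof.* By (A1) and a spectral sequence, it suffices to treat $H^i(\mathfrak b,\Pi^{la}\otimes\nu^{-1})^{B_0}$ for an admissible unitary Banach representation $\Pi$.

Choose a compact open pro-$p$ subgroup $I=\overline N_1T_0N_0$. Resolve the unit ball of $\Pi$ by finite sums of copies of $\mathcal C(I,\mathcal O)$. Passage to locally analytic vectors is exact, and $\mathcal C^{la}(I)$ is $\mathfrak b$-acyclic. So our groups are computed by a complex whose terms are finite sums of copies of $\mathcal C^{la}(\overline N_1)$.

As for overconvergent cohomology [Hn, §§2–3], $\nu(t)U$ lifts to an endomorphism of this complex which preserves integral functions and improves the radius of analyticity. Riesz theory gives the decomposition $Y_0\oplus Y_1$. The eigenvalues of $U$ have absolute value at most $|\nu(t)|^{-1}$, and this is less than $|a|$ if $\nu<\lambda$. ∎

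**Lemma 2.2.** *Let $X$ be a bounded complex of finite free $U(\mathfrak g)$-modules with a compatible algebraic action of $G$. Suppose that its cohomology is finite-dimensional, with trivial actions of $\mathfrak g$ and $G$. Then, for $Y\in D^b(\mathscr O)$, the filtration defined by the truncations of $X$ splits:*
$$\operatorname{Ext}^i(X\otimes Y,\mathcal B)\cong\bigoplus_j\operatorname{Ext}^{i-j}(Y,\mathcal B)\otimes H^{-j}(X)^\vee .$$
*The splitting is equivariant for $B(\mathbf Q_p)\times G(\mathbf A_f^p)$.*

*Proof.* We show that each $x\in H^{-j}(X)^\vee$ lifts to a $G(\mathbf A_f)$-invariant class in $\operatorname{Ext}^j(X,\mathcal A)$. Cup product with such classes gives the splitting, as in the Leray–Hirsch theorem.

Consider the spectral sequence
$$\operatorname{Ext}^i(C,\mathcal A)\otimes H^{-j}(X)^\vee\Rightarrow\operatorname{Ext}^{i+j}(X,\mathcal A),$$
and pass to the generalized kernel of $\theta$. By (A3), the first factor becomes $\mathsf H^i=\varinjlim H^i(\mathrm{Sh}^{tor},\mathcal O)$.

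Choose a prime $q\ne p$ at which $G$ is split, and a hyperspecial subgroup $K_q$. Let $h_q$ be a compactly supported $K_q$-bi-invariant probability measure whose support generates $K_qG^{sc}(\mathbf Q_q)$. It acts as the identity on $(\mathsf H^0)^{K_q}$.

We claim that $h_q-1$ is bijective on $(\mathsf H^i)^{K_q}$ for $i>0$. Otherwise Hodge symmetry gives a nonzero holomorphic $i$-form on some smooth compactification which is fixed by $h_q$. This form is square-integrable for the invariant metric. The equality case of the triangle inequality shows that it is fixed by $G^{sc}(\mathbf Q_q)$. By strong approximation, its pullbacks to the symmetric domain are invariant under $G^{sc}(\mathbf R)$. But there is no invariant form of type $(i,0)$, since the centre of a maximal compact subgroup has no invariants on such covectors. This proves the claim.

Hence $1\otimes x$ has a unique $K_q$-invariant lift $\sigma_q$ in the generalized kernels of $\theta$ and $h_q-1$. By uniqueness, $\sigma_q$ is fixed by $G(\mathbf A_f^q)$. For a second such prime $q'$ it follows that $\sigma_q=\sigma_{q'}$. So $\sigma_q$ is fixed by $G(\mathbf A_f)$. ∎

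## 3. Statement of the classicality theorem

Assume that $\lambda+\delta$ is dominant. Assume that its stabilizer $W_\lambda$ is generated by the reflections $s_1,\dots,s_r$ in mutually orthogonal simple roots $\alpha_1,\dots,\alpha_r$. Finally, assume given $w\in W$ such that
$$\langle\alpha_i,\mu_0\rangle=\pm1\ \text{ for all } i,\qquad\text{where }\mu_0=w^{-1}\mu.$$
This is what we mean by *non-degenerate*. The character $\psi=w(\lambda+\delta)$ of $Z(\mathfrak l)$ is then regular for $\mathfrak l$, and lies in the same $\mathfrak l$-chamber as $w\delta$.

Let $R$ be the irreducible representation of $G$ with extremal weight $-\lambda$. Let $\mathsf T X=(X\otimes R)_\delta$ be the translation from infinitesimal character $\lambda+\delta$ to $\delta$. Let $\mathcal V$ be the irreducible representation of $L$ with extremal weight $-w\lambda$.

Let $\mathcal B\in\{\mathcal A,\mathcal A_c,\mathcal A/\mathcal A_c\}$. There are two commuting actions of $Z(\mathfrak l)$ on $\mathcal B\otimes\mathcal V$: one through $\mathcal B$, and the diagonal one. Both are locally finite on $[Y,\mathcal B\otimes\mathcal V]^i$. For the second this holds because $Z(\mathfrak l)$ is finite over $Z(\mathfrak g)$. For the first it then follows from Kostant's theorem [Ko], by which tensoring shifts an infinitesimal character only by weights of the finite-dimensional factor. Define
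$$\mathbf H^i(Y,\mathcal B)\subset[Y,\mathcal B\otimes\mathcal V]^i$$
to be the direct summand on which the two actions have generalized eigenvalues $\psi$ and $w\delta$.

We also need deformed Verma modules. Let $\hat\Lambda_C$ be the completed local ring of $\mathfrak t^*$ at $\lambda$, with maximal ideal $\mathfrak a$ and universal weight $\lambda+u$. Let $\hat M$ be the Verma module of weight $\lambda+u$ over this ring, and put $M_k=\hat M/\mathfrak a^k\hat M$. A choice of logarithm makes $B(\mathbf Q_p)$ act on $M_k$, so the definitions above apply to it.

**Proposition 3.1.** *For $X=M(y\cdot\lambda)$ or $X=M_k$ there are natural isomorphisms $\mathbf H^i(\mathsf TX,\mathcal B)\cong[X,\mathcal B]^i_\psi$. They commute with the Hecke operators and with the action of $Z(\mathfrak l)$ through $\mathcal B$.*

*Proof.* For a complex of sheaves, let a subscript denote derived torsion at a maximal ideal of $Z(\mathfrak l)$, computed by the stable Koszul complex. This commutes with cohomology on $\mathcal X$. Put $\mathcal B'=(\mathcal B_\psi\otimes\mathcal V)_{w\delta}$. Then
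$$\mathbf H^i(\mathsf TX,\mathcal B)=[X\otimes R,\mathcal B']^i=[X,\mathcal B'\otimes R^\vee]^i .$$

The bundle $\mathcal O_{\mathcal F\ell}\otimes R^\vee$ is filtered by the irreducible constituents of $R^\vee|_L$. By Kostant's theorem, the characters of $Z(\mathfrak l)$ on the resulting pieces of $\mathcal B'\otimes R^\vee$ are among the $w\delta+e$, with $e$ a weight of the constituent. Only those in $W(\lambda+\delta)$ contribute. This forces $e=w\lambda$, by [Hu, 7.5]. That weight occurs once, in the constituent $\mathcal V^\vee$.

So the group equals $[X,(\mathcal B'\otimes\mathcal V^\vee)_\psi]^i$. Translation for $\mathfrak l$ between the regular characters $\psi$ and $w\delta$ is an equivalence. Hence the adjunction map $\mathcal B_\psi\to(\mathcal B'\otimes\mathcal V^\vee)_\psi$ is a quasi-isomorphism. ∎

Let $\mathfrak q\supset\mathfrak b$ be the parabolic subalgebra with simple roots $\alpha_1,\dots,\alpha_r$. The module $\mathsf T\hat M$ has a Verma flag with highest weights $x\cdot0+u$, for $x\in W_\lambda$. These agree on the centre of the Levi factor of $\mathfrak q$, so $\mathsf T\hat M$ is induced from $\mathfrak q$. The Casimir element $\Omega_i$ of the $i$-th $\mathfrak{sl}_2$ therefore defines an endomorphism of it.

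Put $u_i=\langle u,\alpha_i^\vee\rangle$. Over the fraction field the flag splits, and $\Omega_i$ acts on the $x$-summand by $(\varepsilon_i+u_i)^2$, where $x\alpha_i=\varepsilon_i\alpha_i$. Define
$$N_i=\tfrac12(\Omega_i-1-u_i^2).$$
It acts on that summand by $\varepsilon_iu_i$, so $N_i^2=u_i^2$.

At $u=0$ we have
$$\mathsf TM(\lambda)=\operatorname{Ind}_{\mathfrak q}(P\boxtimes\dots\boxtimes P),$$
where $P$ is the projective cover of $M(-2)$ in $\mathscr O(\mathfrak{sl}_2)$. Here $N_i$ is the nonzero nilpotent endomorphism of the $i$-th factor. By Proposition 3.1, the $N_i$ act on $[M_k,\mathcal A]^j_\psi$. On these groups
$$\theta=\text{const}+\langle u,\mu_0\rangle+\tfrac12\sum_i\langle\alpha_i,\mu_0\rangle(N_i-u_i).\tag{3.1}$$

To see this, note that the two actions of $\theta$ on $\mathcal A\otimes\mathcal V$ differ by a scalar. Since $w\delta$ is regular, the completions of $Z(\mathfrak g)$ at $\delta$ and of $Z(\mathfrak l)$ at $w\delta$ coincide. So the diagonal $\theta$ can be computed on $\mathsf T\hat M$. On the $x$-summand it is $\text{const}+\langle w(\delta+x^{-1}u),\mu\rangle$, and $x^{-1}u=u+\frac12\sum(\varepsilon_i-1)u_i\alpha_i$. This gives (3.1).

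Let $e_i$ denote $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ acting on the $i$-th factor of $(C^2)^{\otimes r}$.

**Theorem 3.2.** *Assume:*

*(a) the maps $[M(\lambda),\mathcal A_c]^{i,\natural}\to[M(\lambda),\mathcal A]^{i,\natural}$ are bijective, and these spaces vanish for $i\ne D$;*

*(b) the $C[N_1,\dots,N_r]$-module $V=[M(\lambda),\mathcal A]^{D,\natural}_\psi$ has a direct summand $Y\otimes(C^2)^{\otimes r}$, with $Y\neq0$, on which $N_i=b_i\otimes e_i$ for commuting nilpotent endomorphisms $b_i$ of $Y$.*

*Then $\mathfrak m$ occurs in the interior cohomology of an automorphic vector bundle at some finite level.*

## 4. Crossing the walls

Fix $\mathcal B$. Call $Y\in D^b(\mathscr O)$ good, or null, if all the $\mathbf H^i(Y,\mathcal B)$ are. Each class is a thick subcategory. In this section we prove:

**Proposition 4.1.** *If $\mathsf TM(y\cdot\lambda)$ is good, or null, then so is $M(y\cdot0)$.*

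Let $\Theta_s$ be the wall-crossing functor for a simple reflection $s$. Let $\mathfrak p_s$ be the corresponding minimal parabolic subalgebra, with its quotient $\mathfrak{sl}_2$.

We recall the derived twisting functors $\mathsf A_y$; see [AS]. For a simple reflection with negative root vector $f$, the functor sends $Y$ to the cone of $Y\to U(\mathfrak g)[f^{-1}]\otimes_{U(\mathfrak g)}Y$, conjugated by that reflection. In general one composes these along a reduced expression for $y$. They preserve $D^b(\mathscr O)$ and commute with wall-crossing. Moreover $\mathsf A_yM(x\cdot0)=M(yx\cdot0)$ if the lengths of $y$ and $x$ add.

Let $ys>y$, and let $\Theta$ be a product of wall-crossing functors. On the derived category of the principal block of $\mathscr O(\mathfrak{sl}_2)$ define
$$\Phi=\Theta\circ\mathsf A_y\circ\operatorname{Ind}_{\mathfrak p_s}.$$
It sends $P$, $M(0)$, $M(-2)$ to $\Theta\Theta_sM(y\cdot0)$, $\Theta M(y\cdot0)$, $\Theta M(ys\cdot0)$ respectively.

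**Lemma 4.2.** *Let $Z$ be a bounded complex in $\mathscr O(\mathfrak{sl}_2)$ whose cohomology modules are sums of copies of $C$. Then, as $\mathbf T[U]$-modules,*
$$\mathbf H^i(\Phi Z,\mathcal B)\cong\bigoplus_j\mathbf H^{i-j}(\Phi C,\mathcal B)\otimes H^{-j}(Z)^\vee .$$

*Proof.* We first extend $Z$ to $\mathfrak g$. For a Lie algebra $\mathfrak h$, let $\mathcal R_{\mathfrak h}$ be the standard free resolution of $C$. The Killing form gives an invariant $3$-cocycle $\omega(x_1,x_2,x_3)=([x_1,x_2],x_3)$ on $\mathfrak g$. Its restriction to $\mathfrak p_s$ is inflated from a generator of $H^3(\mathfrak{sl}_2)$.

Let $\mathcal E$ be the exterior algebra on one generator of degree $3$. Contraction with $\omega$ makes the quasi-isomorphisms
$$\mathcal R_{\mathfrak{sl}_2}\leftarrow\mathcal R_{\mathfrak p_s}\to\mathcal R_{\mathfrak g}$$
linear over $\mathcal E$. Also $\mathcal E\to R\mathrm{End}_{\mathfrak{sl}_2}(C)$ is a quasi-isomorphism. Since $Z$ is an iterated cone of shifts of $C$, it is isomorphic to $\mathcal R_{\mathfrak{sl}_2}\otimes_{\mathcal E}Q$ for a finite semi-free differential graded module $Q$. Put $X=\mathcal R_{\mathfrak g}\otimes_{\mathcal E}Q$. Then $X|_{\mathfrak p_s}\cong Z$, and $X$ satisfies the hypotheses of Lemma 2.2.

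The tensor identity gives $\operatorname{Ind}Z\cong X\otimes\operatorname{Ind}C$. Tensoring with $X$ commutes with wall-crossing. It also preserves the complexes on whose cohomology $f$ is locally nilpotent, and those on whose cohomology $f$ is bijective. So it commutes with localization at $f$. As $X$ is isomorphic to its conjugates, it commutes with twisting too. Thus $\Phi Z\cong X\otimes\Phi C$ in the derived category of $\mathfrak g$-modules.

This isomorphism is $B$-invariant. Indeed, $B$ acts trivially on $\mathfrak g$-Ext groups between objects of $D^b(\mathscr O)$. So $\operatorname{Hom}(X\otimes\Phi C,\Phi Z)$ is an algebraic representation of $B$ filtered by trivial ones. On it $T$ acts trivially, and the conjugates of $T$ generate $B$.

Now apply Lemma 2.2 to $\mathcal B\otimes\mathcal V$. The filtration there is stable under both actions of $Z(\mathfrak l)$. A direct summand of a split filtered module is split, which gives the statement for $\mathbf H$. ∎

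**Lemma 4.3.** *If $\Phi P$ is good, or null, then so are $\Phi M(0)$ and $\Phi M(-2)$.*

*Proof.* We treat goodness; the other case is identical. Let $P_k$ be the complex $P\to\dots\to P$ in degrees $-k,\dots,0$, whose differential is the nilpotent endomorphism. That endomorphism has kernel $M(0)$ and image $M(-2)$. So the cohomology of $P_k$ is $M(0)$ in degree $-k$, the dual Verma module $M(0)^\vee$ in degree $0$, and $C$ in every degree between. The complex $\Phi P_k$ is good.

Choose $c$ such that, for these three modules $Z_0$, the group $\mathbf H^i(\Phi Z_0,\mathcal B)$ vanishes when $|i|>c$. Take $k$ even and much larger than $c$. Put $Z=\tau_{[-k+1,-1]}P_k$. Then
$$\mathbf H^{k/2}(\Phi Z,\mathcal B)=\mathbf H^{k/2}(\Phi P_k,\mathcal B).$$
By Lemma 4.2, this good module contains every $\mathbf H^i(\Phi C,\mathcal B)$ as a direct summand. Hence $\Phi C$ is good, and so is $\Phi Z$.

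Next use the triangle $\tau_{<0}P_k\to P_k\to M(0)^\vee$. In degrees $i\le c+1$, the groups $\mathbf H^i$ of $\Phi\tau_{<0}P_k$ and of $\Phi Z$ agree. So $\Phi M(0)^\vee$ is good. Finally, $M(-2)=M(0)^\vee/C$, and $M(0)$ is an extension of $C$ by $M(-2)$. ∎

*Proof of Proposition 4.1.* For every $x\in W_\lambda$ we have
$$\mathsf TM(y\cdot\lambda)=\Theta_{s_1}\cdots\Theta_{s_r}M(yx\cdot0).$$
Lemma 4.3 removes the last wall-crossing functor, for all $x$ at once. Repeat this $r$ times. ∎

## 5. Proof of the classicality theorem

First take $\mathcal B=\mathcal A/\mathcal A_c$. If $y\notin W_\lambda$, then $y\cdot\lambda<\lambda$. By Lemma 2.1, hypothesis (a) and Proposition 3.1, every $\mathsf TM(y\cdot\lambda)$ is null. By Proposition 4.1 and the BGG resolution, $C$ is null. Granting goodness for $\mathcal A$, which is shown next, we obtain
$$\mathbf H^*(C,\mathcal A_c)^\natural\xrightarrow{\ \sim\ }\mathbf H^*(C,\mathcal A)^\natural .\tag{5.1}$$

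The condition at $w\delta$ fixes the eigenvalue of $\theta$, so only one of the sheaves in (A3) contributes. Thus (5.1) is a direct summand of the map from subcanonical to canonical cohomology of one bundle $\Omega^i\otimes\mathcal V$. It remains to show that $\mathbf H^*(C,\mathcal A)^\natural\ne0$.

Now take $\mathcal B=\mathcal A$. The same results show that every $M(y\cdot0)$ is good, and that it is null if $y\notin W_\lambda$. So every object of the principal block is good. The kernel of $\operatorname{Ind}_{\mathfrak q}C\to C$ is built from the $M(y\cdot0)$ with $y\notin W_\lambda$, by the parabolic BGG resolution. It therefore suffices to show that $\operatorname{Ind}_{\mathfrak q}C$ is not null. For $r=0$ this says that $V\ne0$, so assume $r\ge1$.

Let $P_\infty$ be the complex $\dots\to P\to P$, and put
$$\mathbf P=\operatorname{Ind}_{\mathfrak q}(P_\infty\boxtimes\dots\boxtimes P_\infty).$$
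Each group $\mathbf H^{D+j}(\mathbf P,\mathcal A)$ depends only on a bounded part of this complex. Let $m_j$ be the dimension of its $\natural$-part. We estimate $m_j$ in two ways.

The terms of $\mathbf P$ are sums of copies of $\mathsf TM(\lambda)$. By (a), $m_j$ is the dimension of the $j$-th cohomology of
$$\Bigl(V\otimes C[y_1,\dots,y_r],\ \sum\pm N_iy_i\Bigr),\qquad\deg y_i=1 .$$
For one variable, the complex $Y^2\to Y^2\to\cdots$ with differential $b\otimes e$ is the sum of $Y$ and of copies of $Y\xrightarrow{b}Y$, one starting in each degree. So by (b), our complex has a direct summand which is a sum of Koszul complexes of $b_1,\dots,b_r$ on $Y$. There is one for each $(j_1,\dots,j_r)\in\mathbf N^r$, starting in degree $\sum j_i$. The commuting nilpotent $b_i$ have a nonzero common kernel. Hence
$$m_j\ge\binom{j+r-1}{r-1}.$$

On the other hand,
$$H^{-j}(\mathbf P)=\bigoplus_{j_1+\dots+j_r=j}\operatorname{Ind}_{\mathfrak q}\bigl(\boxtimes_iH^{-j_i}(P_\infty)\bigr).$$
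The summands with all $j_i>0$ equal $\operatorname{Ind}_{\mathfrak q}C$. The others belong to a finite list of good modules. There are $O(j^{r-2})$ of them, and none if $r=1$ and $j>0$.

Suppose $\operatorname{Ind}_{\mathfrak q}C$ were null. The hyper-Ext spectral sequence would then give $m_j=O(j^{r-2})$, with $m_j=0$ for large $j$ if $r=1$. This contradicts the lower bound, and Theorem 3.2 is proved. ∎

## 6. Hida theory and $\Lambda$-adic Galois representations

Let $\rho$ be as in Theorem 1.2. Let $G\subset\operatorname{Res}_{F/\mathbf Q}\mathrm{GSp}_{2g}$ be the subgroup with similitude in $\mathbf G_m$, with its Hilbert–Siegel datum. Put $G^1=\operatorname{Res}_{F/\mathbf Q}\mathrm{Sp}_{2g}$ and $T^1=T\cap G^1$.

By local class field theory, the characters $\chi_{v,j}\epsilon^{-(g+1-j)}$ define a unitary character of $T^1(\mathbf Q_p)$. It is algebraic near $1$. Extend its algebraic part to a weight $\lambda$ of $T$. The coordinates of $\lambda+\delta$ on $T^1$ are the $h_{\tau,j}$.

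By (2) and (3), $\lambda+\delta$ is dominant and its singular simple roots are mutually orthogonal. They come from the equalities $h_{\tau,j}=h_{\tau,j+1}$ and $h_{\tau,g}=0$. Modulo the centre, the conjugates of $\mu$ are the vectors $(\pm\frac12)_{\tau,j}$. Choose $\mu_0$ with opposite signs on each pair of equal weights. Then the assumptions of §3 hold.

Choose a torsion-free pro-$p$ group $T_0$ of the form $T_0^1\times Z_0$, with $Z_0$ central, such that the above character equals $\lambda$ on $T_0^1$. Put $\Lambda=\mathcal O[[T_0]]$ and $\Lambda^1=\mathcal O[[T_0^1]]$.

Let $S$ be a finite set of primes containing $p$, the ramified primes and one auxiliary prime, but not $\ell$. Let $K^p$ be hyperspecial outside $S$ and sufficiently small at $S$. Let $\bar{\mathfrak m}$ be the maximal ideal attached to $\bar\rho$ in the Hecke algebra of $G^1$.

**Lemma 6.1.** *At every level $K^pK_p$, the mod $p$ cohomology localized at $\bar{\mathfrak m}$ is the same with and without compact support, and is concentrated in degree $D$.*

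*Proof.* The boundary of the Borel–Serre compactification is stratified by proper parabolic subgroups. Their Levi factors are products of general linear groups and a smaller symplectic group. By the Galois representations of [Sc] for these factors, every boundary eigensystem has a reducible $n$-dimensional Galois representation; this is the argument of [NT, §4]. Since $\bar\rho$ is absolutely irreducible, the boundary cohomology vanishes at $\bar{\mathfrak m}$.

By the main theorem of [YZ], at an eigensystem which is generic at an odd unramified prime, $H^i_c$ vanishes for $i>D$ and $H^i$ vanishes for $i<D$. This requires $p$ to exceed the Coxeter number $2g$. Genericity at $\ell$ follows from (4). ∎

Put $\Pi=\widetilde H^D(K^p,E)_{\bar{\mathfrak m}}$. By the lemma, its restriction to a small compact open subgroup $I$ is a finite sum of copies of $\mathcal C(I,E)$. Hida theory now has its usual consequences.

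* The dual $\mathbf M$ of the ordinary part of the unit ball of $\Pi^{N_0}$ is finite free over $\Lambda$.
* Ordinary vectors which are finite under $T_0$ are locally analytic.
* The fibre of $\mathbf M$ at a dominant algebraic weight is dual to classical ordinary cohomology.

Let $\mathbf h\subset\operatorname{End}_\Lambda(\mathbf M)$ be generated by $\mathbf T$, $\Lambda$ and $T^1(\mathbf Q_p)$. At sufficiently regular weights these operators act semisimply. So $\mathbf h$ is reduced, and its points of such weights are Zariski dense.

At each of these points, [A] and the results recalled in [BLGGT, §2.1] give an orthogonal Galois representation. It is ordinary, with diagonal characters given by the action of $T^1(\mathbf Q_p)$ as above. Since $\bar\rho$ is absolutely irreducible, these representations interpolate over $\mathbf h$.

**Proposition 6.2.** *There is a point $x$ of $\mathbf h[1/p]$, of weight $\lambda$, which gives $\rho$ and the characters $\chi_{v,j}$.*

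*Proof.* We use the method of Khare and Wintenberger. Let $\mathsf R$ be the universal ring for deformations of $\bar\rho$ to $\mathrm{SO}_n$, unramified outside $S$, together with deformations of the $\bar\chi_{v,j}$. Let $\mathcal G$ be the projective $\mathsf R$-scheme classifying, for each $v\mid p$, a Borel subgroup which contains the local image and has these diagonal characters. Let $\mathsf R^{ord}$ define the reduced closure of the image of $\mathcal G[1/p]$.

*The ring $\mathsf R^{ord}$ is finite over $\Lambda^1$.* Make the usual soluble CM base change $K'/K$, preserving (5). We may arrange that $\bar\rho$ is trivial above $S$, that its lifts are unipotently ramified away from $p$, and that the local degrees at $p$ exceed $n(n-1)/2+1$.

The ordinary conjugate self-dual deformation ring of $\bar\rho\bar\epsilon^{-g}$ over $K'$ is finite over its Iwasawa algebra [T1, Corollary 8.7]. By [T2, Proposition 3.14], its local conditions at $p$ admit all triangular lifts in characteristic zero. The ring $\mathsf R^{ord}$ is finite over it, by [BLGGT, Lemma 1.2.3] and because the diagonal characters are roots of characteristic polynomials. The Iwasawa algebra acts through a ring finite over $\Lambda^1$.

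*The dimension of $\mathsf R^{ord}[1/p]$ at $\rho$ is at least $gd$.* Write $\mathfrak s=\mathfrak{so}_n(E)$, with Borel subalgebras $\mathfrak s_v$ for $v\mid p$. The tangent and obstruction spaces of $\mathcal G$ at $\rho$ are $H^1$ and $H^2$ of the fibre of
$$R\Gamma(G_{F,S},\mathfrak s)\to\bigoplus_{v\mid p}R\Gamma(F_v,\mathfrak s/\mathfrak s_v).$$
Here $H^0=0$. By Poitou–Tate duality, $H^3$ is a quotient of $H^0(F,\mathfrak s(1))^\vee=0$. By (1), the Euler characteristic formulas give
$$h^1-h^2=d(g^2+g)-dg^2=gd.$$
The diagonal characters are distinct, so they determine the Borel subgroups. Hence $\mathcal G\to\operatorname{Spec}\mathsf R$ is quasi-finite at $\rho$, and the bound follows.

So $\rho$ is a point of an integral quotient $A$ of $\mathsf R^{ord}$ which is a finite extension of $\Lambda^1$. The points of $A[[Z_0]]$ of sufficiently regular dominant algebraic weight are Zariski dense. By [T1, Theorem 9.1] and soluble descent, each arises from a self-dual cuspidal representation of $\mathrm{GL}_n(\mathbf A_F)$ with trivial central character.

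By [A], each then arises from a cuspidal representation of $G^1$ which is discrete series at infinity and an ordinary principal series at $p$. Only finitely many inertial types occur away from $p$, so one level $K^p$ serves for all of them. They therefore occur in $\mathbf M$.

By density, the eigensystem with values in $A[[Z_0]]$ factors through the subalgebra of $\mathbf h$ generated by $\Lambda$ and the operators from $G^1$. Specialize it at $\rho$ and $\lambda$, and take for $x$ any point of $\mathbf h$ above the result. ∎

Let $\hat\Lambda$ and $\hat{\mathbf h}$ be the completions of $\Lambda[1/p]$ at $\lambda$ and of $\mathbf h[1/p]$ at $x$. Put
$$\hat V=\operatorname{Hom}_{\hat\Lambda}(\mathbf M\otimes_{\mathbf h}\hat{\mathbf h},\hat\Lambda).$$
This is a nonzero finite free $\hat\Lambda$-module, with commuting actions of $\hat{\mathbf h}$ and $G_{\mathbf Q}$. We also have $\hat\rho:G_F\to\mathrm{SO}_n(\hat{\mathbf h})$.

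For $v\mid p$, the restriction $\hat\rho|_{G_{F_v}}$ lies in a Borel subgroup over $\hat{\mathbf h}$. Indeed, choose an element of $E[G_{F_v}]$ on which the $n$ diagonal characters take distinct values at $x$. Its eigenvectors define a flag over $\hat{\mathbf h}$. At each generic point there is a stable flag with these characters, by properness and the density of classical points. It must be the flag of eigenvectors. As $\hat{\mathbf h}$ is reduced, that flag is stable.

Let $F'$ be the Galois closure of $F$. The conjugates of $\hat\rho$ give a homomorphism $\varrho:G_{F'}\to\mathrm{SO}_n(\hat{\mathbf h})^d$.

**Lemma 6.3.** *Let $\mathfrak p$ be a prime of $\hat{\mathbf h}$ lying over a prime of $\hat\Lambda$ of height at most one. Then $\varrho\bmod\mathfrak p$ has Zariski dense image.*

*Proof.* Let $H$ be the identity component of the Zariski closure. By Sen's theorem, applied to the Artinian quotients of $\hat{\mathbf h}/\mathfrak p$, the Sen operator lies in $\operatorname{Lie}H$ after extension of scalars. The $gd$ coordinates of its semisimple part are independent affine-linear functions on weight space. Modulo $\mathfrak p$ they satisfy at most one $\mathbf Q$-linear relation. So $H$ has rank at least $gd-1$.

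The $d$ projections of $H$ are isomorphic, so each has rank $g$. In each, the standard representation has a one-dimensional zero weight space. The irreducible constituents are permuted transitively, because $\hat\rho\bmod\mathfrak p$ is absolutely irreducible. Only one of them contains the zero weight, so there is only one. A connected irreducible subgroup of $\mathrm{SO}_{2g+1}$ of full rank is the whole group.

By Goursat's lemma, $H$ is a product of diagonally embedded copies of $\mathrm{SO}_n$. The corresponding partition of the embeddings of $F$ is stable under $G_{\mathbf Q}$, so its parts have equal size. If that size exceeded one, the rank of $H$ would be at most $gd/2<gd-1$. ∎

Let $\mathbf S$ be the exterior tensor product of the $d$ spin representations. Its weights are the conjugates of $\mu$ modulo the centre, each occurring once. On an open subgroup $\Gamma$ of $G_{F'}$, lift $\varrho$ to $\mathrm{Spin}_n(\hat{\mathbf h})^d$.

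**Proposition 6.4.** *After shrinking $\Gamma$, there are a nonzero finite $\hat{\mathbf h}$-module $\hat Y$ and a character $\kappa:\Gamma\to\hat{\mathbf h}^\times$ such that $\hat V\cong\mathbf S(\varrho)\otimes\kappa\otimes_{\hat{\mathbf h}}\hat Y$, with $\Gamma$ acting trivially on $\hat Y$.*

*Proof.* The Eichler–Shimura relation [Le, Wu] says that at a good prime split in $F$, Frobenius is killed by the Hecke polynomial. It holds on $\Pi$, where smooth vectors are dense, and hence on $\hat V$.

The roots of that polynomial are the eigenvalues of Frobenius on $\mathbf S(\varrho)$, multiplied by a common scalar. The square of this scalar is the value of a continuous character, given by the central character and a power of $\epsilon$. Let $\kappa$ be a square root of this character on $\Gamma$. By Chebotarev's theorem, for every $\gamma\in\Gamma$, the action of $\gamma^2$ on $\hat V\otimes\kappa^{-1}$ is killed by its characteristic polynomial on $\mathbf S(\varrho)$.

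We first work at a geometric generic point of $\hat{\mathbf h}$, with fibre $V'$ of $\hat V\otimes\kappa^{-1}$, following Nekovář [Ne]. Let $H$ be the Zariski closure of $\Gamma$ in $\mathrm{GL}(V')\times\mathrm{Spin}_n^d$. We may assume it connected. By Lemma 6.3 it surjects onto $\mathrm{Spin}_n^d$.

The above relation holds on $H$, and a general element has distinct squared eigenvalues on $\mathbf S$. So a general element of $H$ is semisimple, and a maximal torus is its own centralizer. Moreover, every weight of $V'$ is a weight of $\mathbf S$. Hence a Levi subgroup of $H$ maps isomorphically to $\mathrm{Spin}_n^d$, and every composition factor of $V'$ is the minuscule representation $\mathbf S$.

The Lie algebra of the unipotent radical thus embeds in a sum of copies of $\operatorname{End}(\mathbf S)$. Every constituent of $\operatorname{End}(\mathbf S)$ has a zero weight. Since the torus is self-centralizing, the radical is trivial. So $V'$ is a sum of copies of $\mathbf S$.

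It follows that the action of $\hat{\mathbf h}[\Gamma]$ on $\hat V\otimes\operatorname{Frac}\hat\Lambda$ extends to the matrix algebra $\operatorname{End}_{\hat{\mathbf h}}(\mathbf S(\varrho)\otimes\kappa)$. By Lemma 6.3, Burnside's theorem and Nakayama's lemma, $\hat{\mathbf h}[\Gamma]$ surjects onto this algebra after localization at any height one prime of $\hat\Lambda$. So the algebra preserves all these localizations of $\hat V$. As $\hat V$ is free over $\hat\Lambda$, it is their intersection. Morita equivalence now gives the proposition. ∎

## 7. Modularity of orthogonal representations

*Proof of Theorem 1.2.* Let $\mathfrak m$ be given by $x$, take $t\in T^1(\mathbf Q_p)$, and put $a=x(t)/\lambda(t)$. Hypothesis (a) of Theorem 3.2 follows from Lemma 6.1 and the $\mathfrak b$-acyclicity of $\Pi^{la}$. We check (b). A subscript $C$ denotes completed extension of scalars.

The generalized $x$-eigenspace in $[M_k,\mathcal A]^D$ is $\hat V_C\otimes_{\hat\Lambda_C}(\hat\Lambda_C/\mathfrak a^k)^\vee$. Letting $k$ vary, we obtain an action of $Z(\mathfrak l)\otimes_{Z(\mathfrak g)}\hat\Lambda_C$ on $\hat V_C$. We also obtain operators $N_i$ on the summand $\hat V_\psi$, which satisfy $N_i^2=u_i^2$ and (3.1). The quotient $\hat V_\psi/\mathfrak a\hat V_\psi$ is a direct summand of $V$.

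Over $\operatorname{Frac}\hat\Lambda_C$, this algebra is a product of fields indexed by the conjugates $\mu'$ of $\mu$. On the factor $\mu'$ we have
$$\theta=\langle\lambda+\delta+u,\mu'\rangle+\text{const}.$$
These values are distinct. The summand $\hat V_\psi$ corresponds to the $\mu'$ in $W_\lambda\mu_0$.

By (A2), $\theta$ is also the Sen operator, which we compute from Proposition 6.4. The Sen operator of $\varrho$ lies in a Borel subalgebra, and its diagonal part is $\lambda+\delta+u$ restricted to $T^1$. Every positive root of the dual group other than the $\alpha_i^\vee$ takes a unit value on this diagonal part. After a unipotent conjugation, the operator is therefore
$$(\lambda+\delta+u)+\sum_ib_iE_i,\qquad b_i\in\hat{\mathbf h}_C,$$
where $E_i$ is a root vector for $\alpha_i^\vee$. At $x$ the two terms commute, and their sum is semisimple because $\rho$ is Hodge–Tate. **So every $b_i$ lies in the maximal ideal of $\hat{\mathbf h}_C$.**

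Compare the two lists of eigenvalues of $\theta$. Both have $2^{gd}$ members, so they coincide. Comparing their sums identifies the contribution of $\kappa$ with the central term. Hence the weight $\mu'$ of $\mathbf S$ corresponds to the factor $\mu'$.

The weights in $W_\lambda\mu_0$ span a subspace $(C^2)^{\otimes r}$ of $\mathbf S$, on which the $i$-th copy of $\mathfrak{sl}_2$ acts through the $i$-th factor. It follows that $\hat V_\psi=(C^2)^{\otimes r}\otimes\hat Y_C$. On this module
$$\theta=c(u)+\tfrac12\sum_iN_i',\qquad N_i'=\begin{pmatrix}u_i&2b_i\\0&-u_i\end{pmatrix}\ \text{on the $i$-th factor},$$
where $c(u)$ is the mean of the $2^r$ eigenvalues. Formula (3.1) reads
$$\theta=c(u)+\tfrac12\sum_i\langle\alpha_i,\mu_0\rangle N_i .$$

Each of the families $(N_i)$ and $(N'_i)$ is commuting, with squares $u_i^2$. The sums $\sum\pm u_i$ are distinct. So on each eigenspace of $\theta$ over the fraction field, $N_i'$ and $\langle\alpha_i,\mu_0\rangle N_i$ are the same scalar. As $\hat V_\psi$ is torsion-free, $N_i=\pm N_i'$.

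Modulo $\mathfrak a$ this gives $N_i=\pm2b_i\otimes e_i$. The $b_i$ are nilpotent on the nonzero finite-dimensional space $\hat Y_C/\mathfrak a\hat Y_C$. This is hypothesis (b).

By Theorem 3.2, $\mathfrak m$ occurs in interior coherent cohomology. Such classes are represented by square-integrable automorphic forms [Ha], which we restrict to $G^1$. The Hecke eigenvalues lie in a number field, because automorphic bundles and Hecke correspondences have models over a number field. The transfer to $\mathrm{GL}_n$ is given by [A]. ∎

*Proof of Theorem 1.4.* Let $F_0$ be the field cut out by $\bar\rho$ and $\bar\epsilon$. Choose an abelian sextic CM field $K_0$ linearly disjoint from $F_0$. By [BLGGT, Proposition 3.3.1], there is a CM field $K\supset K_0$, Galois over $\mathbf Q$ and linearly disjoint from $F_0$, over which $\bar\rho\bar\epsilon^{-g}$ is ordinarily automorphic. Let $F$ be its maximal totally real subfield.

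The group $\bar\rho(G_{K(\zeta_p)})$ is adequate because $p\ge2(n+1)$, by the appendix to [T1]. This gives (5). By Chebotarev's theorem there is a good prime $\ell\equiv1\pmod p$, split in $F$, at which $\bar\rho(\mathrm{Frob}_\ell)$ has distinct eigenvalues. This gives (4). The diagonal characters remain distinct over $F$, since their ratios have infinite order. Theorem 1.2 now applies to $\rho|_{G_F}$. ∎
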